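# Smooth isometric embeddings of closed manifolds in dimension n(n+1)/2 + 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed smooth Riemannian manifold of dimension $n\ge3$ has a $C^\infty$ isometric embedding into Euclidean space of dimension $n(n+1)/2+1$. Such embeddings uniformly approximate every strictly short map. This determines the optimal dimension in Nash's theorem for closed manifolds to within one.

## 1. Introduction

Put $s_n=n(n+1)/2$. For $u:M\to\mathbb R^q$ write $g_u=du\cdot du$. The map $u$ is *strictly short* for a metric $g$ if $g-g_u$ is positive definite.

**Theorem 1.** *Let $(M,g)$ be a closed smooth Riemannian manifold of dimension $n\ge3$, and let $q\ge s_n+1$. Every strictly short smooth map $M\to\mathbb R^q$ is a uniform limit of $C^\infty$ isometric embeddings. In particular, $(M,g)$ has a $C^\infty$ isometric embedding into $\mathbb R^{s_n+1}$.*

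The existence statement extends to compact manifolds with boundary, by extending the metric to the double.

**Previous global results.** Nash [N2] embedded closed manifolds in dimension $n(3n+11)/2$. Gromov [G1] lowered this to $s_n+2n+3$. The best general bound has been Günther's [Gü],
$$\max(s_n+2n,\ s_n+n+5).$$
At least $s_n$ dimensions are needed in general [GR, Appendix 1]. See [G2] and [P] for discussions of this gap. By Theorem 1, for $n\ge3$ **the optimal dimension for closed $n$-manifolds is $s_n$ or $s_n+1$.** For $n=3,4,5$ we obtain $7,11,16$ in place of Günther's $14,19,25$.

A recent preprint [O1] shows that closed surfaces *immerse* isometrically in $\mathbb R^4$. For embeddings the restriction $n\ge3$ is necessary, since the round $\mathbb{RP}^2$ has no smooth isometric embedding in $\mathbb R^4$ [GR, Appendix 4].

**Previous local results.** Analytic metrics embed locally in $\mathbb R^{s_n}$ by the Janet–Cartan theorem. Smooth three-dimensional metrics do so near points of nonzero curvature [BGY, NM, C+]. Recent preprints treat the smooth local problem for $n=4$ [L] and $n\ge5$ [YW], and give a counterexample for $n=2$ [O2]. We do not decide whether $s_n$ suffices globally, and we do not treat noncompact manifolds.

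**Method.** The classical global proofs use free maps, which do not exist below dimension $s_n+n$. We require freeness only on one hyperplane at each point. In general these hyperplanes cannot be chosen continuously, and a corrugation in one direction can destroy freeness on the others. We avoid both problems in three steps.

1. We solve the Gauss equation globally, as a problem in topology (§4).
2. We construct a short embedding that is exactly isometric, with nearly this second fundamental form, outside finitely many disjoint small sets (§5).
3. On each small set a single hyperplane field suffices. There we insert periodic patterns that are free along these hyperplanes (§§6–7).

The remaining error is removed by the correction theorem of §3. That theorem is a weighted $n$-dimensional version of the small-oscillation scheme in [O1], and it uses Källén's iteration [K]. Step 2 is inspired by holonomic approximation [EM, MT]. Step 3 uses figure-eight loops, as in Thurston's corrugations, and an identity of Günther.

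## 2. Conventions and quoted tools

Put $m=n-1$ and $N=q-n$, so that $N\ge s_m+1$. Let $\nabla$ be the Levi-Civita connection of $g$, and let $\mathrm{II}_u$ be the second fundamental form of an immersion $u$.

A vector-valued symmetric form on a vector space $T$ is a linear map $B:S^2T\to E$. It is *free* if it is injective. A covector $\xi\ne0$ is *good* if $B$ is injective on $S^2\ker\xi$. The form is *nondegenerate* if it has a good covector. The good covectors then form a dense Zariski-open set.

We use three standard facts.

**(N) Nash's stage** [N1]. Let $u$ be a smooth embedding of $M$ of codimension at least two. Let $k\ge0$ be a smooth symmetric tensor with compact support in an open set $\Omega$. For every $\eta>0$ there is a smooth embedding $u'$ with $|u'-u|<\eta$ and $|g_{u'}-g_u-k|<\eta$. It is joined to $u$ by a regular homotopy with compact support in $\Omega$.

**(G) Convex integration** ([G1, §2.4.3], [EM, Theorem 18.4.1]). Consider an open first-order relation for sections of a vector bundle. A principal subspace is the set of 1-jets at a point with given value and given restriction to a hyperplane. Suppose the complement of the relation meets each principal subspace in everything, in nothing, or in an affine subspace of codimension at least two. Then a formal solution that is holonomic near a closed set can be replaced by a genuine solution. The genuine solution agrees with it near that set and is arbitrarily $C^0$-close to its underlying section.

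**(E) Stability of embeddings.** Suppose $u$ embeds $M$, $u_k\to u$ uniformly, and $|du_k(X)-du(X)|\le\frac12|du(X)|$ for all $X$. Then $u_k$ is an embedding for large $k$. Indeed, the inequality gives injectivity on balls of a fixed radius, and uniform convergence separates the other pairs of points.

## 3. Removing a small error

**Proposition 2.** *Let $r\ge2$. There are $c_0=c_0(n)\in(0,\frac14)$ and $J=J(n,r)$, and for each $C\ge1$ a number $\delta_0=\delta_0(n,q,r,C)\in(0,1)$, with the following property.*

*Let $g_*$ be a metric on $M$, let $\mu\ge\mu_0(g,g_*,r,C)$, and measure all norms and distances with $G=\mu^2g_*$. Let $F\subset M$ be compact, with closed $1$-neighbourhood $F^+$. Let $u:M\to\mathbb R^q$ be an immersion, $g'$ a metric, $h=g'-g_u$, $\omega>0$ a smooth function, and $0<\delta\le\delta_0$. Assume that on $F^+$:*

* **(P1)** *$g_u\ge\omega^2G$; $\ |\nabla^ju|\le C\omega$ for $2\le j\le J$; and $|\nabla^j\omega|\le C\omega$, $|\nabla^jh|\le C\omega^2$ for $j\le J$.*
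* **(P2)** *Each tangent space contains a hyperplane $H$ with $|\mathrm{II}_u(A)|\ge\omega|A|/C$ for all $A\in S^2H$.*
* **(P3)** *$|h-\delta\omega^2G|\le c_0\delta\omega^2$.*

*Then there is a smooth $v$, supported in $F^+$, such that $|\nabla^jv|\le\delta^{1/4}\omega$ for $j\le r$, and $g_{u+v}\le g'$ on $F^+$ with equality on $F$. If $g'$ ranges over a $C^\infty$-bounded family and the other data are fixed, the maps $v$ can be chosen $C^\infty$-bounded.*

*Proof.* As $\mu\to\infty$, the pair $(G,\nabla)$ on unit balls converges smoothly to the Euclidean one in suitable coordinates. So estimates involving a fixed number of derivatives do not depend on $g_*$ once $\mu$ is large. Let $F_k$ be the closed $2^{-k-1}$-neighbourhood of $F$.

**Phases.** Fix $s_n$ Euclidean covectors whose squares form a basis and sum to the identity. By (P1), (P2) and compactness, at each point some rotation makes all of them uniformly good for $\mathrm{II}_u/\omega$. They remain so on a ball whose radius depends only on $C$.

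Cover $F_0$ by such balls with bounded overlap. We obtain functions $\varphi_\alpha$, linear in the coordinates, cutoffs $\chi_\alpha$, and linear functionals $L_\alpha$ such that on $F_0$
$$A=\sum_\alpha\chi_\alpha^2L_\alpha(A)\,d\varphi_\alpha^2,\qquad L_\alpha(A)\ge c>0\ \text{ if }|A-G|\le3c_0 .$$
Here $c_0$ depends only on the fixed covectors.

Colour the indices with boundedly many colours so that overlapping supports have different colours. Multiply the phases by constants that grow rapidly with the colour, and rescale the $L_\alpha$ accordingly. Then $d\varphi_\alpha\pm d\varphi_\beta$ is also uniformly good on overlaps, for $\alpha\ne\beta$. These properties persist when $u$ changes by a small multiple of $\omega$ in $C^2$.

**Induction.** Put
$$\delta_k=\delta^{(6/5)^k},\qquad \ell_k=\delta_k^{\epsilon_k},\qquad \varkappa_k=\ell_k^{1/20},\qquad \lambda_k=(\varkappa_k\ell_k)^{-1},\qquad\lambda_{-1}=1 .$$
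Here $\epsilon_0=1/(20r)$, and $\epsilon_{k+1}$ will be either $\epsilon_k$ or $0.95\,\epsilon_k$. Then $\lambda_k$ increases, $\lambda_{k-1}\ell_k\le\varkappa_k$, and $\ell_k\ll2^{-k}$.

Starting from $v_0=0$, we construct $v_k$ such that $h_k=g'-g_{u+v_k}$ is nonnegative on $F^+$ and, on $F_k$,
$$|h_k-\delta_k\omega^2G|\le c_0\delta_k\omega^2,\qquad |\nabla^jv_k|\le D_j\omega\lambda_{k-1}^j,\qquad |\nabla^jh_k|\le D_j\omega^2\lambda_{k-1}^j. \tag{1}$$
Each $D_j$, and each constant below, may depend on $C$, on the set of values of $\epsilon$ used so far, and on finitely many bounds of type (P1). It does not otherwise depend on $k$ or $\delta$.

Drop the index $k$ from $\ell,\varkappa,\lambda$. Write $f=O_\ell(b)$ if $|\nabla^jf|\le C_jb\ell^{-j}$ for all $j$. Fix an integer $p\ge60/\epsilon_k$, so that $\varkappa^p\le\delta_k^3$. Take a cutoff $\psi=O_\ell(1)$ with values in $[0,1]$, equal to $1$ on $F_{k+1}$ and supported well inside $F_k$.

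Let $S$ denote mollification at scale $\ell$ by a compactly supported kernel whose moments of orders $1,\dots,p$ vanish. Near $\operatorname{supp}\psi$ put
$$\bar u=u+Sv_k,\qquad A=S\Big(\frac{h_k-\delta_{k+1}\omega^2G}{\delta_k\omega^2}\Big).$$
By (1), for small $\delta_k$, mollification changes $v_k$ by at most $\delta_k^2\omega$ in $C^2$, and it changes the second tensor by at most $\delta_k$. Hence $|A-G|\le2c_0$ and $A=O_\ell(1)$.

**The linear equation for one mode.** Write $w=e(V)+w^\perp$, where $V=w\cdot d\bar u$ and $w^\perp$ is normal to $\bar u$. The linearized metric is
$$\mathcal Lw=2\operatorname{sym}\bar\nabla V-2\,\mathrm{II}_{\bar u}\cdot w^\perp,$$
where $\bar\nabla$ is the connection of $g_{\bar u}$. By (P1), $e=O_\ell(1/\omega)$, $\mathrm{II}_{\bar u}=O_\ell(\omega)$ and $\bar\nabla-\nabla=O_\ell(1)$.

Let $\varphi$ be a uniformly good phase, and let $f=O_\ell(b\omega^2)$. Choose a normal field $z^\perp=O_\ell(b\omega)$ with $-2\,\mathrm{II}_{\bar u}\cdot z^\perp=f$ on $\ker d\varphi$. Then solve
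$$2i\lambda\,d\varphi\odot V=f+2\,\mathrm{II}_{\bar u}\cdot z^\perp$$
algebraically. For $z=e(V)+z^\perp$, the error in $\mathcal L(e^{i\lambda\varphi}z)=e^{i\lambda\varphi}f$ has amplitude $2\operatorname{sym}\bar\nabla V=O_\ell(\varkappa b\omega^2)$. Repeating this $p$ times gives a linear differential operator $f\mapsto z$ with
$$z=O_\ell(b\omega),\qquad \mathcal L(e^{i\lambda\varphi}z)=e^{i\lambda\varphi}\big(f+O_\ell(\delta_k^3b\omega^2)\big). \tag{2}$$

Since $N>s_m$, there is a unit normal $n_\alpha=O_\ell(1)$ orthogonal to $\mathrm{II}_{\bar u}(S^2\ker d\varphi_\alpha)$. For $a_\alpha=O_\ell(\omega)$, apply the same procedure to cancel $\mathcal L(e^{i\lambda\varphi_\alpha}a_\alpha n_\alpha)$. Its first correction is purely tangential, of size $\omega/\lambda$. We obtain
$$z_\alpha=a_\alpha n_\alpha+O_\ell(\varkappa\omega),\qquad \mathcal L(e^{i\lambda\varphi_\alpha}z_\alpha)=e^{i\lambda\varphi_\alpha}O_\ell(\delta_k^3\omega^2),$$
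with $z_\alpha$ depending linearly on $a_\alpha$.

**The quadratic term.** For $A'=O_\ell(1)$ within $3c_0$ of $G$, take $a_\alpha=\omega\psi\chi_\alpha\sqrt{2L_\alpha(A')}$ and
$$w_1=\delta_k^{1/2}\lambda^{-1}\operatorname{Re}\sum_\alpha e^{i\lambda\varphi_\alpha}z_\alpha .$$
The non-oscillating part of $dw_1\cdot dw_1$ is $\delta_k\omega^2(\psi^2A'+R(A'))$, where $R(A')=O_\ell(\varkappa)$. Moreover $R(A')-R(A'')=O_\ell(\varkappa b)$ whenever $A'-A''=O_\ell(b)$.

Let $\vartheta$ be a smooth function with $\vartheta(s)=s^{-2}$ for $s\ge\frac12$. Starting from $A$, iterate $A'\mapsto A-\vartheta(\psi)R(A')$ a total of $p$ times. Then $\psi^2A'+R(A')-\psi^2A$ is $O(\delta_k^3)$ where $\psi\ge\frac12$, and is $O(\varkappa)$ everywhere.

The other terms of $dw_1\cdot dw_1$ have good phases and amplitudes $O_\ell(\delta_k\omega^2)$. By (2), we cancel them with $\mathcal Lw_2$, where $w_2$ has amplitudes $O_\ell(\delta_k\omega)$.

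Put $w=w_1+w_2$ and $v_{k+1}=v_k+w$. Then $w$ is supported in $\operatorname{supp}\psi$, and
$$|\nabla^jw|\le C_j\omega\delta_k^{1/2}\lambda^j, \tag{3}$$
$$h_{k+1}=h_k-\mathcal Lw-dw\cdot dw-2\operatorname{sym}\big(d(v_k-Sv_k)\cdot dw\big). \tag{4}$$
It follows that
$$h_{k+1}=(1-\psi^2)h_k+\psi^2\delta_{k+1}\omega^2G+O(\delta_k^{3/2}\lambda\omega^2),$$
with an additional error $O(\varkappa\delta_k\omega^2)$ only where $\psi<\frac12$. There the term $(1-\psi^2)h_k$ absorbs it. Since $\delta_k^{3/2}\lambda\le\delta_k^{1.4}$, we get $h_{k+1}\ge0$ and the first bound in (1), once $\delta_k$ is small.

By (3) and (4), the $j$-th derivatives of the increments of $v_k$ and $h_k$ are at most $C_j\delta_k^{1/4}\lambda_k^j$ times $\omega$ and $\omega^2$ respectively. As $\sum\delta_k^{1/4}$ is bounded, this gives the other bounds in (1).

**Convergence.** For a given finite set of values of $\epsilon$, the step works whenever $\delta_k$ is below a threshold independent of $k$. The threshold for $\epsilon_0$ involves finitely many derivatives of the data. This defines $J$ and $\delta_0$.

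Pass to the $i$-th value of $\epsilon$ only when $\delta_k$ is below its threshold and the corresponding constants in (3), for $j\le r+i$, are at most $\delta_k^{-1/8}$. Then $\epsilon_k\to0$, and (3) shows that $v_k$ converges in every $C^j$, with the stated bound for $j\le r$. One schedule serves for a bounded family. ∎

## 4. A global solution of the Gauss equation

For $B:S^2T\to E$ with $E$ Euclidean, put $\mathcal G(B)_{ijkl}=B_{ik}\cdot B_{jl}-B_{il}\cdot B_{jk}$.

**Proposition 3.** *Let $n\ge3$, and let $\nu$ be a Euclidean bundle of rank $N\ge s_m+1$ with $TM\oplus\nu$ stably trivial. There is a smooth, everywhere nondegenerate $B:S^2TM\to\nu$ such that $\mathcal G(B)$ is the curvature tensor $R_g$.*

Call $B$ *flat* if $\mathcal G(B)=0$. Call it *regular* if $d\mathcal G_B$ maps onto the space of algebraic curvature tensors. Regular flat forms make up a manifold.

Regard the elements of $S^2T$ as quadrics on $T^*$. The linear functionals on curvature tensors are the elements $\sigma$ of the kernel of the multiplication $S^2(S^2T)\to S^4T$. The pairing is $\sigma(\mathcal G(B))=\sum_\alpha\sigma(B^\alpha,B^\alpha)$, where the $B^\alpha$ are the components of $B$. Such a $\sigma$ annihilates the image of $d\mathcal G_B$ exactly when $\sigma\in S^2(\ker B)$. Thus:

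> $B$ is regular if and only if the quadrics in $\ker B$ satisfy no quadratic relation.

A covector $\xi$ is good exactly when a basis of $\ker B$ has independent differentials at $\xi$. So nondegenerate forms are regular. We also note that two non-proportional quadrics have independent differentials at a generic point. Otherwise Euler's identity would make their ratio constant.

### 4.1. Sums of squares

A *sum of $r$ squares* is a form $\sum_{\alpha=1}^r\nu_\alpha\otimes\xi_\alpha^2$ with $\xi_\alpha\ne0$ and with the $\nu_\alpha$ nonzero and orthogonal. It is flat. Its kernel consists of the quadrics vanishing at all the $\xi_\alpha$.

**Lemma 4.** *A sum of $r$ squares is regular in each of the following cases.*

1. *$\dim T=3$, and three of the $\xi_\alpha$ are pairwise non-proportional.*
2. *$\dim T=4$, $r\ge5$, and the $\xi_\alpha$ are generic.*
3. *$\dim T=n\ge6$, $r\ge s_{n-2}$, and the $\xi_\alpha$ are generic.*

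*Proof.* Let $x_i$ be a basis of $T$ and $e_i$ the dual basis. Adding squares preserves regularity.

(1) The quadrics vanishing at $e_1,e_2$ have the single relation
$$(x_1x_2)(x_3^2)=(x_1x_3)(x_2x_3). \tag{5}$$
It survives the addition of $\xi_3$ only if all four of these quadrics vanish at $\xi_3$. This forces $\xi_3$ to be proportional to $e_1$ or $e_2$.

For (2) and (3), regularity is Zariski-open, so one example suffices. Include all the $e_i$. A relation is then a form $\sigma(b)=\sum c_{ij|kl}b_{ij}b_{kl}$, summed over pairings of four-element sets, where the three coefficients of each set add up to zero.

Now add $\xi_I=\sum_{i\in I}e_i$ for a triple $I$. The condition $\sigma(\xi_I^2,\cdot)=0$ reads
$$\sum_{\{i,j\}\subset I\setminus\{k,l\}}c_{ij|kl}=0\qquad\text{for all }k\neq l. \tag{6}$$
Taking $k\in I$ and $l\notin I$ kills all coefficients of four-element sets containing $I$. This proves (2).

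For $n=6$ use the triples $123,145,246,356$, which gives ten covectors in all. Only the sets $1256$, $1346$, $2345$ remain. Equation (6) with $k,l\notin I$ kills two coefficients of each, namely
$$c_{12|56},\ c_{15|26};\qquad c_{13|46},\ c_{14|36};\qquad c_{23|45},\ c_{24|35}.$$
Hence $\sigma=0$.

To pass from $n$ to $n+1$, take $s_{n-2}$ generic covectors on $T$, with kernel $\mathcal K$. On $T\oplus\mathbb Rt$ add $t^*$ and $t^*+\xi_\alpha$ for $\alpha\le n-2$. This gives $s_{n-1}$ covectors. The new kernel is $\mathcal K\oplus t\langle l_1,l_2\rangle$, where $l_1,l_2$ span the annihilator of $\xi_1,\dots,\xi_{n-2}$.

Grade a relation by its degree in $t$. Only degree one can be nontrivial, and it gives $l_1A_1+l_2A_2=0$ with $A_i\in\mathcal K$. Then $A_1=l_2x$ and $A_2=-l_1x$ for a linear form $x$. This $x$ vanishes at the other $s_{n-3}\ge n$ generic covectors, so $x=0$. ∎

Let $d=\dim T$. We impose the following invariant, nonempty, Zariski-open conditions on $r$-tuples of covectors.

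* Any $d$ or fewer of them are independent.
* Their squares have maximal rank, and so do the restrictions of the squares to a generic hyperplane.
* The conclusions of Lemma 4 hold when applicable.
* For each $c$, the complex quadrics of corank at least $c$ that vanish at all of them form a cone of dimension at most $\max(0,s_d-s_c-r)$.

The last condition is nonempty because quadrics of corank at least $c$ have codimension $s_c$, and each generic point lowers the dimension of a nonzero cone by one.

Call a tuple *general* if it extends to an $N$-tuple all of whose subfamilies satisfy these conditions. This is an open condition. A general tuple of length less than $N$ stays general when a generic covector is added.

**Lemma 5.** *Let $T,E$ be Euclidean bundles over $M$, with $E$ of rank $N'\le N$. There is a continuous $B:S^2T\to E$ that is a sum of general squares at each point. The set where it has $N'-i$ terms lies in a finite union of submanifolds of codimension at least $i$. This set is finite for $i=n$ and empty for $i>n$.*

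*Proof.* Choose a self-adjoint endomorphism $A$ and a section $s$ of $E$. Stratify the pairs $(A,s)$ by the eigenvalue multiplicities and by which spectral projections of $s$ vanish. The frontier of a stratum lies in strata of higher codimension. Take $(A,s)$ transverse to all strata.

Order the eigenvalues as $a_1\le\dots\le a_{N'}$. Call the index $k$ *lost* if $a_k$ is multiple, or if it is simple and the projection $P_ks$ vanishes. Multiplicity $j\ge2$ has codimension $s_j-1\ge j$. So a stratum with $i$ lost indices has codimension at least $i$.

For $k=1,\dots,N'$ in turn, choose a fine triangulation and a smooth covector field $\xi_k$ near each of its top simplices. We can arrange that fields from distinct triangulations are general wherever their simplices meet. Indeed, near a given point this imposes finitely many open dense conditions on the new field. Take the codimension-one skeleton $\Sigma_k$ transverse to all intersections of the strata and the earlier simplices. Then
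$$B=\sum_k\operatorname{dist}(x,\Sigma_k)\,\min_{l\ne k}|a_k-a_l|\ (P_ks)\otimes\xi_k^2$$
is continuous. Its $k$-th term vanishes exactly when $k$ is lost or $x\in\Sigma_k$. The assertions follow by transversality. ∎

### 4.2. General position among flat forms

**Lemma 6.** *Let $B$ be regular and flat, with image $E_1\subset E=E_1\oplus E_2$. Let $Z$ be a closed complex algebraic set of forms, invariant under $GL(E_{\mathbb C})$. Suppose the complex $E_2$-valued forms $b$ with $B\oplus b\in Z$ have codimension at least $c$. Then near $B$ the set $Z$ has codimension at least $c$ in the real manifold of regular flat forms.*

*Proof.* The complex flat forms near $B$ make up a manifold. Its tangent space at $B$ consists of the pairs $(a,b)$, with $a$ an $E_1$-valued element of $\ker d\mathcal G_B$ and $b$ arbitrary.

Suppose $B_k\oplus b_k\in Z$ tends to $B$, and $t_kb_k\to b$ for scalars $t_k\neq0$. Then $B\oplus b\in Z$, by invariance and closedness. So the tangent cone at $B$ of the set of flat forms in $Z$ has codimension at least $c$. A complex variety has the same local dimension as its tangent cone, and its real points have no larger real dimension. ∎

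If such a set $Z$ is also $GL(T)$-invariant and has codimension greater than $n$ along a section of regular flat forms, transversality lets us perturb the section to avoid $Z$.

**Lemma 7.** *Let $\dim T=n$ and $\dim E=s_m+1$, and let $B$ be regular and flat. Degenerate forms have codimension greater than $n$ among the flat forms near $B$ in each of these cases:*

1. *$n\le5$, and restriction to a generic hyperplane does not lower the rank of $B$;*
2. *$n\ge6$, and $B$ is a sum of at least $s_{n-2}$ general squares.*

*Proof.* We may assume that $B$ is degenerate. In both cases its rank then equals its rank on a generic hyperplane. We apply Lemma 6, adding the scalar components of $b$ one at a time. If the final form is degenerate, at least two components fail to raise the rank on a generic hyperplane.

Let $B'$ be the form just before such a failure. The failing component annihilates the span $U\subset(\ker B)_{\mathbb C}$ of the nonzero spaces $\ker B'\cap S^2\ker\xi$, taken over generic $\xi$. So the codimension is at least twice the least possible value of $\dim U$.

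The quadrics of $U$ have dependent differentials at every point. Hence $\dim U\ge3$, which proves (1).

For (2), the set $\{(A,\xi):0\ne A\in U,\ A\xi=0\}$ has dimension at least $n+1$. So for some $c$, the elements of $U$ of corank $c$ have dimension $e\ge n+1-c$. Generality gives $e\le 2n-1-s_c$. Therefore $c(c-1)/2\le n-2$, which for $n\ge6$ forces $c\le n/2$. Thus $\dim U\ge e\ge n/2+1$. ∎

### 4.3. Proof of Proposition 3

After splitting off trivial line bundles we may assume $N=s_m+1$. It suffices to find a continuous flat nondegenerate section. Such a section can be smoothed among regular flat forms. The implicit function theorem then gives a nearby section with $\mathcal G=\epsilon^2R_g$, and we divide it by $\epsilon$.

**The case $n\ge6$.** Lemma 5 gives a section with at least $N-n=s_{n-2}$ general squares at each point. Apply Lemmas 4 and 7.

**The case $n=3$.** Write $TM=H\oplus\mathbb R$ and $a=w_1(M)$. Wu's formula gives $w_2(M)=a^2$, so $\nu$ has $w_1=a$ and $w_2=0$. By the splitting principle the same holds for $S^2H\oplus\mathbb R$. These two classes determine a rank-four bundle over a 3-complex, so the two bundles are isomorphic.

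Give $S^2H$ the $L^2$ inner product of quadrics on the unit circle of $H^*$. This is a totally symmetric 4-tensor. Hence an isometric inclusion $S^2H\to\nu$ is flat and free. Its pullback to $TM$ is flat and nondegenerate.

**The cases $n=4,5$.** Choose a unit section $\nu_0$ of $\nu$, and put $\nu'=\nu_0^\perp$, of rank $s_m$. For a covector $\xi\ne0$ let $H=\ker\xi$, and let $\pi:T\to H$ be the orthogonal projection. For a flat $B_H:S^2H\to\nu'$ consider the flat form
$$B=\nu_0\otimes\xi^2+\pi^*B_H. \tag{7}$$
Its kernel is $\ker B_H\oplus tH$, where $t$ spans $H^\perp$.

Let $Z'$ be the set of $B_H$ whose kernel has dimension at least three or contains a pencil $x\langle y,z\rangle$, with $x,y,z$ linear. If $B_H\notin Z'$, its kernel has no quadratic relation and no linear syzygy. Grading by $t$ then shows that $B$ is regular.

If $B_H$ is free, $B$ is nondegenerate. Otherwise Lemma 7(1) applies, because on a generic hyperplane $\xi^2$ becomes the square of a generic covector of $H$. So it suffices to construct a flat section that at each point is either nondegenerate or of the form (7) with $B_H\notin Z'$.

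*For $n=5$*, take $\xi$ nowhere zero. Lemma 5 gives $B_H$ with $r\ge5$ general squares at each point, and it is regular by Lemma 4. In Lemma 6, $b$ restricts to a square matrix on $\ker B_H$, of size $10-r$. Corank at least three has codimension $9$. A pencil $x\langle y,z\rangle$ vanishes at no more than $3+2$ general covectors in dimension four. So $\ker B_H$ contains no such pencil if $r\ge6$, and finitely many if $r=5$. Killing one of them has codimension $10$. Hence $B_H$ can be perturbed to avoid $Z'$.

*For $n=4$*, take $B':S^2TM\to\nu'$ from Lemma 5. It has between two and six terms. Take a generic 1-form $\xi$. Its zeros are the centres of small balls on which $B'$ has six terms. Away from the zeros put $B_H=B'|_H$.

On the punctured balls, $B_H\notin Z'$. Indeed, $\ker B'$ contains no pencil $x\langle y,z\rangle$. Also, the six restricted covectors span $H^*$ and give at least five distinct projective points, so $B_H$ has rank at least four.

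Where $B'$ has at least four terms, the restricted covectors span $H^*$. The remaining set has dimension at most one, and there they are pairwise independent, by the genericity of $\xi$. By Lemma 4(1), $B_H$ is therefore regular except at finitely many points, where it is a sum of two squares.

At such a form the cokernel of $d\mathcal G$ is spanned by (5). Five of the six Gauss equations define a 31-dimensional manifold. On it, the sixth function is critical along the 15-dimensional manifold of sums of two squares. Its Hessian has signature $(8,8)$ in the four unused normal directions, since (5) has signature $(2,2)$. By the Morse–Bott lemma, the nearby regular flat forms have the homotopy type of $S^7\times S^7$. So we can redefine $B_H$ on small 4-balls to make it regular everywhere.

In the 30-dimensional manifold of regular flat forms, rank at most three has codimension at least $9$, by Lemma 6. Forms whose kernel is a pencil $x\langle y,z\rangle$ depend on at most $24$ parameters:

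* four for the pencil;
* six for the Gram form, which is a functional on the 15-dimensional space $S^4H$ vanishing on the 9-dimensional space $x\langle y,z\rangle S^2H$;
* fourteen for an orthonormal 4-frame in $\mathbb R^6$.

So $B_H$ can be perturbed to avoid $Z'$, without change on the balls around the zeros of $\xi$.

Use (7) outside these balls. Inside them, replace $\pi^*B_H$ by the pullback of $B'$ under $(1-\vartheta)\,\mathrm{id}+\vartheta\pi$, where $\vartheta$ goes from $0$ near the centre to $1$ near the boundary. Where $\vartheta<1$ this pullback is a sum of six general squares, so it is nondegenerate. ∎

## 5. Isometric embeddings outside small sets

A *$d$-dust* is a finite disjoint union of compact sets, each of diameter less than $d$. A sufficiently small closed neighbourhood of a $d$-dust is a $d$-dust. Given a $d$-dust $D$, there is $d'>0$ such that $D\cup D'$ is a $d$-dust for every $d'$-dust $D'$. To see this, choose $d'$ so that each piece of $D'$ meets at most one piece of $D$, and attach it to that piece.

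**Proposition 8.** *Let $u_0$ be a strictly short embedding with normal bundle $\nu$, and let $B$ be as in Proposition 3. For all $d,\beta>0$ there are an embedding $u$, a $d$-dust $D$, and an isometric identification of the normal bundle of $u$ with $\nu$, such that*
$$|u-u_0|<\beta,\quad (1-\beta)g\le g_u\le g\quad\text{on }M,$$
$$g_u=g,\quad|\mathrm{II}_u-B|<\beta\quad\text{on }M\setminus D.$$

### 5.1. Oscillations concentrated on dust

Fix $3^n$ smooth nonnegative periodic functions $\rho_c(\theta)$ of mean one, with disjoint supports. Near a compact subset of a chart, take a cubical partition of unity $\chi_i$ with supports of diameter less than $d'$. Colour it with $3^n$ colours $c(i)$ so that supports of the same colour are disjoint. For a coordinate function $t$ put
$$p(x,\theta)=\sum_i\chi_i(x)\rho_{c(i)}(\theta),\qquad Z_\lambda=\{x:(x,\lambda t(x))\in\operatorname{supp}p\}.$$
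Near the compact set, $p$ has mean one in $\theta$. The bounds for $p$ and $\partial_\theta p$ depend only on $n$. The parts of $Z_\lambda$ coming from different indices $i$ are at distance at least $c/\lambda$ from one another. Hence $Z_\lambda$ and its closed $\lambda^{-3/2}$-neighbourhood are $d'$-dusts for large $\lambda$.

Call $f\ge0$ *tame* if $|\nabla^jf|\le C_{j,\epsilon}f^{1-\epsilon}$ for all $j$ and all $\epsilon\in(0,1)$. Positive functions are tame, as are the functions $e^{-1/\sigma}$ for smooth $\sigma\ge0$, and products of tame functions. So tame cutoffs and partitions of unity exist.

In the next lemma, fix a chart $(y^1,\dots,y^m,t)$. The indices $a,b$ refer to $y$, and $i,j$ refer to all the coordinates.

**Lemma 9.** *For each $r\ge2$ there is $r'\ge r$, and for each $C$ there are $c,C'>0$, with the following property.*

*Let $u$ be an embedding and $g_0$ a metric with $g/2\le g_u\le g_0$. Suppose that, off a $d$-dust $D$, we have $g_u=g_0$ and $\mathrm{II}_u$ is nondegenerate. Let $f_0$ be tame, with compact support in the chart, and let $0<\eta\le c$. Suppose that on $\operatorname{supp}f_0\setminus D$:*

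* *$|j^{r'}u|\le C$ and $|j^{r'}f_0|\le\eta$;*
* *the vectors $u_i$ and $u_{ab}$, $a\le b$, have Gram determinant at least $1/C$.*

*Then there are a $d$-dust $D'\supset D$ and an embedding $u'$, arbitrarily $C^0$-close to $u$, such that*

* *on $M$: $\ g_{u'}\le g_1:=g_0+f_0\,dt^2$ and $|du'-du|\le C'\eta$;*
* *off $D'$: $\ g_{u'}=g_1$ and $|j^r(u'-u)|\le C'\eta$.*

The constants do not depend on $D$ or $d$. This is what allows the lemma to be iterated.

*Proof.* Multiply $f_0$ by a tame cutoff to get a function $f$ that vanishes near $D$ and equals $f_0$ outside a small closed neighbourhood $D^+$ of $D$. Choose $d'$ suitable for a slightly larger neighbourhood, and choose $p$ as above near $\operatorname{supp}f$.

Near $\operatorname{supp}f$, a vector field $w$ in the span of the $u_i$ and $u_{ab}$ is determined by $V_i=w\cdot u_i$ and $P_{ab}=w\cdot u_{ab}$. Let $e^i,e^{ab}$ be the corresponding dual frame. We have
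$$(g_{u+w}-g_u)_{ij}=\partial_iV_j+\partial_jV_i-2w\cdot u_{ij}+\partial_iw\cdot\partial_jw. \tag{8}$$

**A formal series.** We find $w=\sum_{k\ge1}\lambda^{-k}w_k(x,\theta)$, periodic in $\theta=\lambda t$, for which (8) equals $f\,dt^2-pS$. Here
$$S=\sigma\,dt^2+2\zeta_a\,dy^a\,dt+\lambda^{-1}f\,|dy|^2,\qquad \sigma=\sum_{k\ge0}\lambda^{-k}\sigma_k(x),\quad \zeta=\sum_{k\ge1}\lambda^{-k}\zeta_k(x).$$

Take $V_{a,1}=0$ and $P_{ab,1}=\frac12pf\delta_{ab}$. With $Y=\partial_\theta V_{t,1}$, the leading $tt$ equation is
$$2Y+\Big|Ye^t+\tfrac12f\,\partial_\theta p\sum_ae^{aa}\Big|^2=f-p\sigma_0 .$$
For small $f$ and $\sigma_0$ it has a unique small solution $Y=\frac12(f-p\sigma_0)+O(f^2+\sigma_0^2)$. Requiring $Y$ to have mean zero determines $\sigma_0=f+O(f^2)$. Thus $|\partial_\theta w_1|\le C'f$, with constants depending only on $C$.

Suppose $w_1,\dots,w_k$ are known. We solve three equations in turn.

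1. The $at$ equation at order $\lambda^{-k}$ is $\partial_\theta V_{a,k+1}=\text{known}-p\zeta_{a,k}$. Choose $\zeta_k$ so that the right side has mean zero, and integrate.
2. The $ab$ equation at order $\lambda^{-k-1}$ determines $P_{ab,k+1}$.
3. The $tt$ equation at order $\lambda^{-k}$ is $2(1+e^t\cdot\partial_\theta w_1)\,\partial_\theta V_{t,k+1}=\text{known}-p\sigma_k$. The coefficient on the left is positive. Choose $\sigma_k$ so that $\partial_\theta V_{t,k+1}$ has mean zero, and integrate.

We always take primitives of mean zero. Every coefficient then lies in the ideal generated by $f$ and its derivatives. So it is supported in $\operatorname{supp}f$ and is $O(f^{1-\epsilon})$ for every $\epsilon$.

Fix $K>8r+4$. Truncate the series at a high order, so that the error in (8) is $O(\lambda^{-K})$ and its $j$-th derivatives are $O(\lambda^{j-K})$.

**Shortness.** Where $f\ge\lambda^{-2K}$, tameness gives $\sigma\ge f/4$ and $|\zeta|=O(\lambda^{-3/4}f)$. So $S\ge0$ there, for large $\lambda$. Elsewhere $S=O(\lambda^{-K})$. Hence
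$$g_{u+w}\le g_1+O(\lambda^{-K})\ \text{ on }M,\qquad g_{u+w}=g_1+O(\lambda^{-K})\ \text{ off }D^+\cup Z_\lambda. \tag{9}$$

**Derivatives off the dust.** Outside $\operatorname{supp}p$, each $w_k$ is locally a polynomial in $\theta$ of degree at most $k$. Its coefficient of $\theta^k$ is a universal smooth function of finite jets of $u$ and $f$, which vanishes when the jet of $f$ vanishes.

For $k=1$ this follows from the equation for $Y$, in which now $p=0$. In the induction step, the known terms in (1) and (3) have degree at most $k$, and those in (2) have degree at most $k+1$. Their top coefficients involve only top coefficients already found, so the constants of integration do not enter.

Consequently, off $Z_\lambda$, the term $\lambda^{-k}(\lambda\partial_\theta)^l\partial_x^\gamma w_k$ vanishes if $l>k$, is universal if $l=k$, and is $O(1/\lambda)$ if $l<k$. Each derivative of $w(x,\lambda t)$ is therefore bounded off $Z_\lambda$, uniformly in $\lambda$. For a suitable $r'$ we also get
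$$|j^rw|\le C'\eta+O(1/\lambda)\qquad\text{off }D^+\cup Z_\lambda .$$
If $c$ is small, $\mathrm{II}_{u+w}$ is nondegenerate on this set, uniformly in $\lambda$.

**Exactness.** Let $D'$ be the closed $\lambda^{-3/2}$-neighbourhood of $D^+\cup Z_\lambda$. It is a $d$-dust for large $\lambda$. Put
$$\mu=\lambda^2,\qquad\omega=\mu^{-2},\qquad\delta=\lambda^{-8r},\qquad \tilde u=(1-\delta\mu^{-2})^{1/2}(u+w).$$
By (9), $g_{\tilde u}\le g_1$ on $M$. Apply Proposition 2 to $\tilde u$, with $g_*=g'=g_1$ and $F=\overline{M\setminus D'}$. The set $F^+$ misses $D^+\cup Z_\lambda$, so the hypotheses hold with a constant independent of $\lambda$. The correction tends to zero in the ordinary $C^r$ norm, since $\delta^{1/4}\mu^{r-2}\to0$. The corrected map is an embedding by (E). ∎

### 5.2. Proof of Proposition 8

**Formal jets.** For each $r$ there are polynomial maps $\Phi_x:T_xM\to T_xM\oplus\nu_x$, depending smoothly on $x$, with
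$$\Phi_x(X)=X+\tfrac12B(X,X)+O(|X|^3),\qquad g_{\Phi_x}-\exp_x^*g=O(|X|^r).$$
We construct them degree by degree. By the Gauss equation, the error of degree two has zero linearized curvature, so a tangential cubic term removes it.

For $k\ge3$, add a normal term $w$ of degree $k$ and a tangential term of degree $k+1$. This changes the metric in degree $k$ by $2(\operatorname{sym}\partial V-B\cdot w)$, where $V$ is an arbitrary homogeneous 1-form of degree $k+1$. Lower degrees do not change. This operator is onto. Indeed, if $dt$ is good, the $ab$ equations can be solved for $w$. The remaining equations express $\partial_tV$ through $y$-derivatives of $V$, and they are solved recursively in powers of $t$. Smooth right inverses of these surjective bundle maps give smooth dependence on $x$.

**Fixed data.** Choose finitely many charts with last coordinates $t_\alpha$, tame cutoffs $\chi_\alpha$, and linear functionals $L_\alpha$ such that
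$$A=\sum_\alpha\chi_\alpha L_\alpha(A)\,dt_\alpha^2$$
for all symmetric tensors $A$. We require that, on $\operatorname{supp}\chi_\alpha$, we have $L_\alpha(g)>0$ and $dt_\alpha$ is good for $B$. This is possible because good covectors are dense.

We shall use Lemma 9 once for each $\alpha$, ending with control of 2-jets. Fix $r$ larger than all the orders this requires.

**Prescribing jets off a dust.** Let $\delta>0$ be small. By (N) there is an embedding $u_1$ near $u_0$, regularly homotopic to it, with $|g_{u_1}-(1-\delta)g|<\delta^2$. Choose isometries $R_x:T_xM\oplus\nu_x\to\mathbb R^q$, smooth in $x$, with $du_1=\sqrt{1-\delta}\,R|_{TM}+O(\delta^2)$. Let $\mathcal J(x)$ be the $r$-jet at $x$ of
$$u_1(x)+\sqrt{1-\delta}\;R_x\circ\Phi_x\circ\exp_x^{-1}.$$
These jets lie in a compact set independent of $\delta$.

We perturb $u_1$ so that its jet approximates $\mathcal J$ off a dust, treating the orders $k=2,\dots,r$ in turn. The discrepancy of order $k$ is a finite sum of terms $a(x)\,dt^k$, where $a$ is vector-valued and supported in a chart, and $t$ is a coordinate function. For each such term add
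$$\lambda^{-k}a(x)P(x,\lambda t),\qquad P\text{ periodic in }\theta,\quad\partial_\theta^kP=1-p .$$
This changes derivatives of order less than $k$ by $O(1/\lambda)$ everywhere. Off $Z_\lambda$, it changes the $k$-th derivative by $a\,dt^k+O(1/\lambda)$.

Each time, first choose $d'$ small enough for the dust already present, and then choose $\lambda$ large. We obtain a $d$-dust $D$ and an embedding $u_2$, as $C^1$-close to $u_1$ as we wish, with $j^ru_2=\mathcal J+O(\delta^2)$ off $D$.

**Making the metric exact.** Put $h=g-g_{u_2}$. Then $h=\delta g+O(\delta^2)$ on $M$, and $j^{r-1}h=O(\delta)$ off $D$. So $h=\sum f_\alpha dt_\alpha^2$, where the functions $f_\alpha=\chi_\alpha L_\alpha(h)$ are tame and satisfy $j^{r-1}f_\alpha=O(\delta)$ off $D$.

Starting from $g_0=g_{u_2}$, apply Lemma 9 to each term. Its constants are independent of $\delta$, so for small $\delta$ its hypotheses persist through the finitely many steps. The final embedding $u$ has $g_u\le g$, with equality off a $d$-dust. It satisfies $du=du_1+O(\delta)$ everywhere, which identifies its normal bundle with $\nu$. Off the dust, $\mathrm{II}_u=B+O(\delta)$. ∎

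## 6. Periodic free models

In this section all forms take values in $\mathbb R^{s_m+1}$. For a field of forms $B$ on the torus $\mathbb T^m=(\mathbb R/2\pi\mathbb Z)^m$, a map $W:\mathbb T^m\to\mathbb R^{s_m+1}$ and a 1-form $V$, put
$$Q_B(W,V)_{ab}=\partial_aW\cdot\partial_bW-2B_{ab}\cdot W+\partial_aV_b+\partial_bV_a .$$
Direct expansion gives
$$Q_B(W+w,\ V+v-w\cdot dW)=Q_B(W,V)+Q_{B+D^2W}(w,v). \tag{10}$$
Let $\eta_j$ run through the covectors $dy^a$ and $dy^a+dy^b$, $a<b$. Their squares form a basis. Put $g^0=\sum\eta_j^2$.

**Proposition 10.** *Let $\mathcal B$ be a compact set of free forms $S^2\mathbb R^m\to\mathbb R^{s_m+1}$. There are $K>0$ and maps $W,V$ on $\mathbb T^m$, jointly smooth in $y$ and the parameter $z=(B_0,\tau)\in\mathcal B\times[0,1]$, which vanish for $\tau=1$ and satisfy*
$$\tau B_0+D^2W\ \text{ is free},\qquad Q_{\tau B_0}(W,V)=K(1-\tau)^2g^0 .$$

*Proof.* We work on a neighbourhood of the parameter set, shrinking it when necessary. All frequencies $\lambda$ are integers.

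**Step 1: freeness.** Choose a smooth $\beta(\tau)>0$ equal to $\tau$ for $\tau\ge\frac12$. Write the free form $\beta B_0$ as $\tau B_0+\sum n_j(z)\eta_j^2$. We replace the terms $n_j\eta_j^2$ by Hessians, one at a time.

At each stage, the vectors that cannot replace $n_j$ without destroying freeness form an affine subspace of codimension two. By (G), there is $Y(z,y,\theta)$, periodic in $\theta$ and zero for $\tau\ge\frac34$, such that $\partial_\theta Y$ is always an allowed replacement. Take a periodic $Y_1$ of mean zero with $\partial_\theta^2Y_1=\partial_\theta Y$. The function $\lambda^{-2}Y_1(z,y,\lambda\eta_j(y))$ has Hessian $\partial_\theta Y\,\eta_j^2+O(1/\lambda)$, as required.

We obtain $W$, zero for $\tau\ge\frac34$, with $\tau B_0+D^2W$ free. For large $K$,
$$K(1-\tau)^2g^0-Q_{\tau B_0}(W,0)=\sum_j a_j^2\eta_j^2,$$
where each $a_j$ is $1-\tau$ times a smooth positive function.

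By (10) and a unimodular change of coordinates, it remains to prove the following claim. *Given a free $B(z,y)$ and such a function $a$, there are $w,v$, vanishing at $\tau=1$, with $Q_B(w,v)=a^2(dy^1)^2$ and $B+D^2w$ free.*

**Step 2: loops.** Let $i,k$ range over $2,\dots,m$. Let $\mathcal N$ be the orthogonal complement of the vectors $B_{ik}$. It has rank $m+1$. Let $\Pi$ be the projection onto it, and put $c_b=\Pi B_{1b}$ for $1\le b\le m$. Together with the cross product $c_0$ of all the entries of $B$, these vectors form a frame of $\mathcal N$. Let $\gamma_0$ be the positive multiple of
$$c_0\sin\theta-c_1\sin2\theta+\sum_ic_i\sin\big((i+1)\theta\big)$$
for which $|\gamma_0|^2$ has mean one. It has two properties.

* Modulo the $c_i$, the vector $\partial_\theta\gamma_0$ never lies on the ray $-[0,\infty)c_1$. Indeed, when $\cos\theta=0$ its $c_1$-component is positive.
* The components of $\gamma_0$, together with $1$ and $|\gamma_0|^2$, are linearly independent functions of $\theta$. This follows by separating odd and even parts.

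We construct loops $\gamma(z,y,\cdot)$ in $\mathcal N$ such that:

1. $\gamma=a\gamma_0$ near $\tau=1$;
2. for $\tau<1$, the $m$ vectors $c_i+\Pi\partial_i\gamma$ and $\partial_\theta\gamma$ are independent;
3. $\gamma$ has mean zero and $|\gamma|^2$ has mean $a^2$.

Condition (2) is a relation to which (G) applies, since $\mathcal N$ has rank $m+1$. The section $a\gamma_0$ satisfies it for $\tau<1$ near $1$. Cutting off the formal derivatives $\Pi\partial_i\gamma$ as $\tau$ decreases extends this to a formal solution for all $\tau<1$. So (G) gives $\tilde\gamma$ satisfying (1) and (2), and arbitrarily close to $a\gamma_0$.

Next choose a density $\varrho$, equal to $1$ plus a linear combination of $1$, $|\tilde\gamma|^2$ and the components of $\tilde\gamma$. We require that $1,\tilde\gamma,|\tilde\gamma|^2$ have $\varrho$-weighted means $1,0,a^2$. This linear system has an invertible Gram matrix and a small right side. Hence $\varrho$ is smooth and positive, and it equals $1$ where $\tilde\gamma=a\gamma_0$.

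Reparametrize each loop by $\int_0^\theta\varrho$. This gives (3). It preserves (2), because each $\partial_i\tilde\gamma$ changes by a multiple of $\partial_\theta\tilde\gamma$.

**Step 3: an approximate solution.** Put $\theta=\lambda y^1$. Start with $w=\lambda^{-1}\Gamma$, where $\Gamma$ is the primitive of $\gamma$ with mean zero. Take $v=\lambda^{-1}v_1\,dy^1$, where $2\partial_\theta v_1=a^2-|\gamma|^2$. The error in the equation is $O(\lambda^{-1})$, and its $ik$ entries are $O(\lambda^{-2})$.

Remove the error of order $\lambda^{-j}$, for $j=1,2,\dots$, as follows.

* If $j\ge2$, cancel the $ik$ entries by adding $\lambda^{-j}w'(y,\theta)$ to $w$, with $w'$ in the span of the $B_{ik}$. No error of order $\lambda^{1-j}$ appears, since $\gamma\cdot\partial_\theta w'=0$.
* Cancel the mean of the first row by adding $\lambda^{-j}\bar w(y)$ to $w$, with $\bar w\in\mathcal N$. This is possible because $c_1,\dots,c_m$ are independent. The additional terms $\gamma\cdot\partial_b\bar w$ have mean zero.
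* Cancel the rest of the first row by adding $\lambda^{-j-1}v'(y,\theta)$ to $v$.

For any $L$ we thus reach an error that is $O(\lambda^{-L})$ in $C^3$. All the terms vanish at $\tau=1$.

The entries of $\tilde B=B+D^2w$ are
$$B_{ik}+O(1/\lambda),\qquad B_{1i}+\partial_i\gamma+O(1/\lambda),\qquad B_{11}+\lambda\partial_\theta\gamma+O(1-\tau).$$
Divide the last one by $1+\lambda a$. For $\tau$ in a sufficiently small fixed neighbourhood of $1$, these vectors are uniformly independent, by (1) and the first property of $\gamma_0$. For the other values of $\tau$ they are uniformly independent for large $\lambda$, by (2).

So the map $w\mapsto\tilde B\cdot w$ has a right inverse $\tilde B^+$ that is bounded uniformly in $\lambda$. Its $C^3$ norm is bounded by a power of $\lambda$ whose exponent does not depend on $L$.

**Step 4: an exact solution.** Günther's identity ([Gü]; see also [P]) states that
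$$\partial_aw\cdot\partial_bw=\mathcal M_{ab}(w)+\partial_a\mathcal P_b(w)+\partial_b\mathcal P_a(w),$$
where
$$(\Delta-1)\mathcal P_a=\Delta w\cdot\partial_aw,$$
$$(\Delta-1)\mathcal M_{ab}=2\sum_c\partial_{ac}w\cdot\partial_{bc}w-\partial_aw\cdot\partial_bw-2\Delta w\cdot\partial_{ab}w .$$
By the Schauder estimates, $\mathcal M$ and $\mathcal P$ are bounded quadratic maps on $C^{2,1/2}(\mathbb T^m)$.

Let $e$ be the remaining error. The equation $Q_{\tilde B}(w',v')=e$ is solved by
$$w'=\tfrac12\tilde B^+\big(\mathcal M(w')-e\big),\qquad v'=-\mathcal P(w').$$
For large $L$ and $\lambda$, the first formula defines a contraction on a small ball. Its fixed point tends to zero in $C^2$ as $\lambda\to\infty$, so freeness persists. It vanishes at $\tau=1$. It is jointly smooth in $(z,y)$, by the implicit function theorem with $z$ and the translations of the torus as parameters. Equation (10) completes the proof of the claim. ∎

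## 7. Proof of Theorem 1

Since $q\ge2n+1$, the given map can be $C^1$-approximated by a strictly short embedding $u_0$. Let $\nu$ be its normal bundle, and take $B$ from Proposition 3. The order of the choices below matters.

**Step 1: data depending only on $B$.** Cover $M$ by finitely many small charts $(y,t)$. On the closure of each, we require that $dt$ is good for $B$, and we fix a section of $\nu$ outside $B(S^2H)$, where $H=\ker dt$. Let $d$ be a Lebesgue number of this cover.

Choose $\beta\in(0,\frac14)$ small. In any of these charts, consider a form on $H$ within $3\beta$ of $B|_H$. Apply the Gram–Schmidt process to its entries and the extra section. This gives an orthonormal frame of $s_m+1$ vectors. In that frame, the form belongs to a fixed compact set $\mathcal B$ of free forms.

Take $K,W,V$ from Proposition 10. Below, $C_1$ denotes constants that depend only on these data and on $J(n,2)$.

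Step 5 will verify (P1) and (P2) with such a constant $C$. Fix $\delta=\delta_0(n,q,2,C)$, and then fix $\varepsilon\in(0,1)$ with $C_1\varepsilon\le c_0\delta/4$.

**Step 2: the dust and an auxiliary metric.** Take $u$ and $D$ from Proposition 8. Choose a compact neighbourhood $D_1$ of $D$, an open set $\Omega\supset D_1$, and a cutoff $\psi\ge0$ equal to $1$ near $\overline\Omega$ whose support is a $d$-dust. Assign one chart to each piece of this dust. Then $y$, $t$, $H$ and $g^0$ are defined near $\operatorname{supp}\psi$. Put
$$g_*=g+\varepsilon^{-2}\psi\,dt^2 .$$
Thus $g_*\ge g$, the two metrics agree on $H$, and $|dt|_{g_*}\le\varepsilon$ on $\Omega$.

Let $\rho\ge0$ be smooth with $\{\rho>0\}=\Omega$. We take $\rho$ small in $C^J$, depending on all previous choices. For large $\mu$ put
$$\kappa=\rho+\frac1\mu,\qquad \tau=\frac1{\mu\kappa}=\frac1{1+\mu\rho},\qquad g_\mu=g-K\rho^2g^0-\delta\kappa^2g_* .$$
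Then $\kappa(1-\tau)=\rho$. A nonnegative smooth function satisfies $|\nabla\rho|\le \mathrm{const}\cdot\rho^{1/2}$. Hence, for each $j\ge1$,
$$\mu^{-j}|\nabla^j\kappa|/\kappa\to0,\qquad \mu^{-j}|\nabla^j\tau|\to0\qquad\text{uniformly as }\mu\to\infty. \tag{11}$$
Also, $\tau\to0$ uniformly on compact subsets of $\Omega$.

**Step 3: preparing the metric deficit.** The embedding $u$ is isometric, with nondegenerate second fundamental form, near $F=M\setminus\operatorname{int}D_1$. Apply Proposition 2 to a slight dilation $(1-\delta'\mu'^{-2})^{1/2}u$, as at the end of Lemma 9. Use the background metric $\mu'^2g$, with $\mu'$ large and $\delta'$ small, both fixed independently of $\rho$. The hypotheses hold for every target metric in a $C^J$-neighbourhood of $g$.

For small $\rho$ and large $\mu$, this neighbourhood contains $g_\mu$. We obtain embeddings $u_\mu$, bounded in $C^\infty$ and $C^2$-close to $u$, with $g_{u_\mu}\le g_\mu$ on $M$ and equality on $F$. Pass to a sequence $\mu\to\infty$ along which $u_\mu\to u_\infty$ smoothly. The limit is an embedding, being $C^1$-close to $u$.

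The tensor $\lim g_\mu-g_{u_\infty}$ is nonnegative and supported in $D_1$. Apply (N) to add it to the metric of $u_\infty$ with high accuracy. This uses a fixed perturbation $v_0$ with compact support in $\Omega$. Its support can be confined to a compact set chosen before the accuracy. Put $\hat u_\mu=u_\mu+v_0$. For large $\mu$,
$$g_{\hat u_\mu}=g_\mu-e_\mu,\qquad |e_\mu|\le\tfrac14c_0\delta\rho^2, \tag{12}$$
where $e_\mu$ is bounded in $C^\infty$ and supported in a fixed compact subset of $\Omega$.

The regular homotopy in (N) identifies the normal bundle of $\hat u_\mu$ with $\nu$. Outside a fixed compact subset of $\Omega$ we have $|\mathrm{II}_{\hat u_\mu}-B|<2\beta$ and $|\nabla^2\hat u_\mu|\le C_1$.

Using a fixed cutoff, interpolate between $B|_H$ and $\mathrm{II}_{\hat u_\mu}|_H$. This gives a form $B_\mu$ on $H$, defined near $\overline\Omega$ and within $2\beta$ of $B|_H$, that equals $\mathrm{II}_{\hat u_\mu}|_H$ outside a fixed compact subset of $\Omega$. Therefore, uniformly,
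$$\tau\,|\nabla^2\hat u_\mu|\le C_1+o(1),\qquad \tau\big(\mathrm{II}_{\hat u_\mu}|_H-B_\mu\big)=o(1). \tag{13}$$

Let $n_\alpha$ be the Gram–Schmidt frame of $B_\mu$, and let $B_0(x)\in\mathcal B$ be its expression in that frame. Let $e^a,e^t$ be the tangent frame dual to the coordinate derivatives of $\hat u_\mu$. All these fields are bounded in $C^\infty$, independently of $\mu$.

**Step 4: inserting the models.** Evaluate $W$ and $V$ at the parameter $(B_0(x),\tau(x))$ and the point $\mu y$, and set
$$w=\frac\kappa\mu\,W^\alpha n_\alpha+\frac{\kappa^2}\mu\,V_ae^a,\qquad U=\hat u_\mu+w .$$
Outside $\Omega$ we have $\tau=1$ and hence $w=0$. So $U$ is smooth on $M$.

By (11), each derivative that does not fall on the variable $\mu y$ costs only a factor $o(\mu)$. In particular,
$$dw=\kappa\,\partial_bW^\alpha n_\alpha\,dy^b+\kappa^2\,\partial_bV_a\,e^a\,dy^b+o(\kappa).$$
With $\hat\nabla$ the connection of $g_{\hat u_\mu}$, we have exactly
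$$g_U-g_{\hat u_\mu}=2\operatorname{sym}\hat\nabla\Big(\frac{\kappa^2}{\mu}V\Big)-2\kappa^2\tau\,\mathrm{II}_{\hat u_\mu}\cdot W^\alpha n_\alpha+dw\cdot dw. \tag{14}$$
By (13), the leading $dy^a\,dy^b$ part of (14) is
$$\kappa^2Q_{\tau B_0}(W,V)=K\kappa^2(1-\tau)^2g^0=K\rho^2g^0 .$$
Thus
$$g_U-g_{\hat u_\mu}=K\rho^2g^0+\kappa^2\big(dt\odot\zeta+E\big),\qquad |\zeta|\le C_1,\quad |E|\le C_1\kappa^2+o(1).$$
The term $dt\odot\zeta$ need not be small for $g$, but its $g_*$-norm is at most $C_1\varepsilon$. Together with (12), this shows that $h=g-g_U$ satisfies
$$|h-\delta\kappa^2g_*|_{g_*}\le c_0\delta\kappa^2, \tag{15}$$
provided $\rho$ was chosen small and $\mu$ is large.

**Step 5: the final correction.** Apply Proposition 2 to $U$, with
$$F=M,\qquad g'=g,\qquad G=\mu^2g_*,\qquad\omega=\kappa/\mu,\qquad r=2.$$

*Condition (P3)* is (15).

*Condition (P1).* We have $\omega^2G=\kappa^2g_*\le g_U$, because $\kappa\ll\varepsilon$. Since $g_*\ge g$, the other bounds follow from
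$$\mu^{-j}|\nabla^j\kappa|_g\le C_1\kappa,\qquad \mu^{-j}|\nabla^jh|_g\le C_1\kappa^2,\qquad \mu^{-j}|\nabla^jU|_g\le C_1\kappa/\mu\quad(j\ge2).$$
These hold for $j\le J$ and large $\mu$, by (11)–(14). For $j\ge3$ we use $\mu^{-j}\nabla^j\hat u_\mu=o(\mu^{-2})$ and $\kappa\ge1/\mu$. The term $\delta\kappa^2g_*$ of $h$ is estimated directly in the $g_*$-norm instead, using (11) and $\mu^{-j}\nabla^jg_*\to0$ for $j\ge1$. Derivatives of the data chosen in Steps 2 and 3 enter only the terms that tend to zero.

*Condition (P2).* On $\Omega$, the normal spaces of $U$ and $\hat u_\mu$ differ by at most $C_1\kappa$. With (13), this gives
$$\mathrm{II}_U|_H=\mu\kappa\big((\tau B_0+D^2W)^\alpha n_\alpha+O(C_1\kappa)+o(1)\big).$$
The forms $\tau B_0+D^2W$ are uniformly free, and $G|_H=\mu^2g|_H$. So (P2) holds on $\Omega$ with a constant of type $C_1$.

Outside $\Omega$ we have $\omega=\mu^{-2}$ and $|\mathrm{II}_U-B|<2\beta$. On $\operatorname{supp}\psi$ use the assigned hyperplane $H$. Elsewhere $g_*=g$, and any chart of the cover supplies a hyperplane.

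Thus $C$ depends only on the data of Step 1, as promised. Proposition 2 gives a smooth $v$ with
$$g_{U+v}=g,\qquad |v|\le\kappa/\mu,\qquad |dv|_g\le C_1\kappa/\varepsilon .$$

As $\mu\to\infty$, the maps $U+v$ converge uniformly to the embedding $u_\infty+v_0$. Their differentials differ from its differential by at most $C_1\max\rho/\varepsilon+o(1)$, which is small. By (E), $U+v$ is an embedding for large $\mu$. Every change made since $u_0$ can be taken arbitrarily small in $C^0$. This proves Theorem 1. ∎

## References

[BGY] R. Bryant, P. Griffiths, D. Yang, *Characteristics and existence of isometric embeddings*, Duke Math. J. 50 (1983), 893–994.

[C+] G.-Q. Chen, J. Clelland, M. Slemrod, D. Wang, D. Yang, *Isometric embedding via strongly symmetric positive systems*, arXiv:1502.04356.

[EM] Y. Eliashberg, N. Mishachev, *Introduction to the h-Principle*, Amer. Math. Soc., 2002.

[G1] M. Gromov, *Partial Differential Relations*, Springer, 1986.

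[G2] M. Gromov, *Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems*, Bull. Amer. Math. Soc. 54 (2017), 173–245.

[GR] M. Gromov, V. Rokhlin, *Embeddings and immersions in Riemannian geometry*, Uspekhi Mat. Nauk 25:5 (1970), 3–62.

[Gü] M. Günther, *Isometric embeddings of Riemannian manifolds*, Proceedings of the International Congress of Mathematicians (Kyoto, 1990), 1137–1143.

[K] A. Källén, *Isometric embedding of a smooth compact manifold with a metric of low regularity*, Ark. Mat. 16 (1978), 29–50.

[L] Z. Long, *Smooth local isometric embeddings in dimension four*, arXiv:2611.10598.

[MT] P. Massot, M. Theillière, *Holonomic approximation through convex integration*, arXiv:2107.04344.

[NM] G. Nakamura, Y. Maeda, *Local smooth isometric embeddings of low-dimensional Riemannian manifolds into Euclidean spaces*, Trans. Amer. Math. Soc. 313 (1989), 1–51.

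[N1] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954), 383–396.

[N2] J. Nash, *The imbedding problem for Riemannian manifolds*, Ann. of Math. 63 (1956), 20–63.

[O1] OpenAI, *Smooth isometric immersions of closed surfaces into Euclidean four-space*, preprint, 2026, github.com/openai/math.

[O2] OpenAI, *A smooth metric with no local isometric immersion into three-space*, preprint, 2026, github.com/openai/math.

[P] A. Petrunin, *Nash's theorem via Günther's trick*, arXiv:2606.13564.

[YW] W. Yang, Y. Wang, *Smooth local isometric and conformal embeddings in optimal dimension*, preprint, hexagon:2610.00378 (2026), as cited in [L].
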